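\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,hscale=0.75,top=3cm,bottom=3.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\B}{\mathbf B}
\renewcommand{\P}{\mathbf P}
\newcommand{\cC}{\mathscr C}
\newcommand{\cG}{\mathscr G}
\newcommand{\cK}{\mathscr K}
\newcommand{\cU}{\mathscr U}
\newcommand{\cW}{\mathscr W}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Sha}{\mathrm{Sha}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Fr}{Frob}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\tr}{tr}
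\DeclareMathOperator{\Tr}{Tr}
\begin{document}
\title{The Hasse principle for intersections of two quadrics\\ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a totally real number field, and in particular over $\Q$, the Hasse principle holds for every smooth intersection of two quadrics in $\P^n$, $n\geq5$. No conjecture is assumed. The new case is $n=5$. Over an arbitrary number field, the only hypothesis needed is the finiteness of Tate--Shafarevich groups of elliptic curves. The rational points come from Heegner points on Shimura curves, through a $2$-converse theorem over totally real fields which is proved here.
\end{abstract}

\section*{Abridged version}

Let $k$ be a number field and let $X\subset\P^n_k$, $n\geq5$, be a smooth complete intersection of two quadrics with a point in every completion of $k$.

\begin{theorem}\label{main}
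If $k$ is totally real, then $X(k)\neq\varnothing$. The same is true for any $k$ if the $2$-primary Tate--Shafarevich groups of elliptic curves over finite extensions of $k$ are finite.
\end{theorem}

Colliot-Th\'el\`ene and Sansuc conjectured that $X(k)\ne\varnothing$ for all $k$ (see \cite[\S16]{CSS}). Wittenberg \cite{W1,W2} deduced this from Schinzel's hypothesis together with the finiteness of Tate--Shafarevich groups of elliptic curves. Theorem~\ref{main} removes both assumptions over totally real fields, and the first one over all number fields. For $n=5$ and fields with a complex place, our result remains conditional. We do not settle the corresponding conjecture for $n=4$.

The proof has three parts. In \S2 we show that certain elliptic curves over totally real fields with small $2$-Selmer group have rank one. In \S3 we deduce a criterion for a rational point on a del Pezzo surface of degree~$4$ whose characteristic polynomial has factors of degrees $1,2,2$. In \S4 we find, over an extension of odd degree, a hyperplane section of $X\subset\P^5$ to which the criterion applies.

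\section{Notation}

All ground fields have characteristic $0$, and $G_F$ is the absolute Galois group of $F$. We write $x\sim y$ if $x/y$ is a square, $(x,y)$ for a quaternion class and $(x,y)_v\in\Z/2$ for its local invariant. The quadratic twist of an abelian variety $A$ by $d$ is $A^d$, and we identify $A^d[2]$ with $A[2]$. The \emph{Kummer class} of a point is its image in $H^1(F,A[2])$. The \emph{torsion classes} are the Kummer classes of the rational $2$-torsion points.

Over a local field, the Kummer image of a principally polarised $A$ is its own orthogonal complement. Suppose that $A$ has good reduction at an odd place $v$. If $v(d)$ is even, the Kummer image of $A^d$ is the unramified subgroup $H^1_{\rm ur}$. If $v(d)$ is odd, it consists of the torsion classes, which are distinct, and it meets $H^1_{\rm ur}$ trivially.

\section{Elliptic curves over totally real fields}

\begin{theorem}\label{conv}
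Let $E$ be a modular elliptic curve over a totally real field $F$, with $E[2]\subset E(F)$ and with a prime of multiplicative reduction. Let $\fq$ be an odd prime at which $E$ is a ramified quadratic twist of a curve with good reduction. Suppose that $\Sel_2(E)$ is generated by the torsion classes and by a homomorphism $\alpha\colon G_F\to E[2]$ which is surjective, unramified at $\fq$, and nontrivial on $G_{F(E[2^\infty])}$. Then $E(F)$ has rank $1$ and $\Sha(E)[2]=0$.
\end{theorem}

For $F=\Q$, a much more general converse theorem has been announced by OpenAI \cite{OA}; the rank zero case is treated in \cite{BT}. We use none of these results, but we borrow an idea from them, which goes back to Ono and Skinner \cite{OS}: twists of minimal $2$-adic valuation are governed by a modular form modulo $2$, and trace identities allow one to merge two twisting primes. Those works also interpolate an Euler system over families of twists. Here that step is replaced by a Selmer computation for twists by two primes.

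We shall use the following results, where $A/F$ is a modular elliptic curve.
\begin{itemize}
\item[(FH)] Let $S$ be a finite set of places containing the infinite and the bad ones. The twists $A^d$ with $d$ in a given class of $\prod_{v\in S}F_v^\times/F_v^{\times2}$ have the same root number. One of them has analytic rank $0$ if this is $+1$, and analytic rank $1$ if it is $-1$ \cite[Theorem~B]{FH}.
\item[(Z)] If $A$ has a multiplicative prime and $L(A,1)\neq0$, then $A(F)$ is finite \cite[Theorem~A]{Zh}.
\item[(DD)] If $A(F)[2]\ne0$, the root number of $A$ is $(-1)^s$, where $s$ is the $2^\infty$-Selmer corank \cite{DD}.
\end{itemize}

\medskip\noindent\textbf{Proof of Theorem \ref{conv}.}
The group $\Sel_2(E)$ has dimension $3$, so it suffices to find a point of infinite order. By the Cassels pairing the $2^\infty$-Selmer corank is $1$. Hence $E$ has root number $-1$.

\medskip\noindent\emph{Step 1: a family of twists.}
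Fix an odd prime $\mathfrak r$ of good reduction. An unramified twist at a multiplicative prime changes the root number. So by (FH) there is a totally negative $e$, of odd valuation at $\fq$ and $\mathfrak r$, such that $A=E^e$ has a multiplicative prime and $L(A,1)\ne0$. Then $A(F)$ is finite and $A$ has good reduction at $\fq$.

Choose a finite set of places $S\not\ni\fq$ containing the infinite and dyadic places, the bad primes of $A$, and the primes other than $\fq$ where $e$ has odd valuation. Enlarge it so that $O_S$ has trivial narrow class group and some $S$-unit $\eta$ is not a square modulo $\fq$. Then $-e\sim\pi_0$ for a generator $\pi_0$ of $\fq O_S$. By a \emph{prime element} we mean a totally positive generator of a prime of $O_S$. Let $\cC$ be the set of nonzero $t\in O_S$ with $t\sim\pi_0$ in $F_v$ for all $v\in S$, and put
\[
M_t=F(\sqrt{-t}),\qquad E_t=A^{-t}=E^{t\pi_0},\qquad F_t=F(E[2^\infty],\sqrt{t\pi_0}).
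\]
The product formula for $(\eta,t\pi_0)$ shows that every $t\in\cC$ has odd valuation at some prime outside~$S$.

Let $W$ be the group of homomorphisms $G_F\to E[2]$ which are unramified outside $S$ and lie in the Kummer image of $E$ at the places of $S$. Let $\pi\in\cC$ be a prime element. Pairing $c\in W$ with the torsion classes of $E_\pi$ gives $c(\Fr_\pi)=0$, by reciprocity. Conversely, any Selmer class becomes unramified at $\pi$ after adding a torsion class. Thus $\Sel_2(E_\pi)=E[2]\oplus W$. The case $\pi=\pi_0$ shows that $W=\langle\alpha\rangle$, so
\begin{equation}\label{selprime}
\Sel_2(E_\pi)=E[2]\oplus\langle\alpha\rangle,\qquad \alpha(\Fr_\pi)=0.
\end{equation}

\medskip\noindent\emph{Step 2: Heegner points.}
By (FH) there is $t_1\in\cC$, squarefree in $O_S$, such that $L(A/M,s)$ has a simple zero at $1$, where $M=M_{t_1}$. The Gross--Zagier formula of Yuan, Zhang and Zhang \cite[\S1.3]{YZZ} gives the following. There is a totally definite incoherent quaternion algebra over the ad\`eles of $F$, split outside $S$, whose finite part $\B$ contains $\widehat M$. Its Shimura curve $\mathscr X=\varprojlim\mathscr X_U$ over $F$ parametrises $A$, and the parametrisations $\varphi\colon\mathscr X\to A$ normalised by the Hodge class span an irreducible representation of $\B^\times$, unramified outside $S$. If $z\in\mathscr X(\overline F)$ is fixed by $M^\times$, then $G_M$ permutes the points $zs$, $s\in\widehat M^\times$, through the reciprocity map. For some $\varphi$, the average of the $\varphi(zs)$ is nonzero in $A(M)\otimes\Q$.

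Hence there are a $\varphi$ fixed by $U^S=\prod_{\mathfrak p\notin S}\mathrm{GL}_2(O_{\mathfrak p})$ and a $g\in\B^\times$, trivial at $S$, for which the average of the $\varphi(zsg)$ is nonzero. This average depends only on $\widehat M^\times gU^S$, that is, on the conductor $cO_S$ of the $O_S$-order of $M$ attached to $g$. Fix $\varphi$, and take $c$ minimal for divisibility.

Let $F_S$ be the product of the $F_v$ for finite $v\in S$. Let $x_0\in\B_S$ be the image of $\sqrt{-t_1}$, and let $j\in\B_S^\times$ anticommute with $x_0$. For a small compact open ideal $\mathfrak a$ of the integers of $F_S$, put
\[
\Lambda=\mathfrak a+\mathfrak ax_0+\mathfrak aj+\mathfrak ax_0j,\qquad U_S=1+\Lambda,\qquad U=U_SU^S.
\]
If $\mathfrak a$ is small enough, $U_S$ is a torsion-free group normalised by $x_0$, its reduced norms are squares of units, and $1+\frac12\Lambda$ consists of invertible elements fixing $\varphi$.

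For each $t\in\cC$ fix $y_t\in\B$ of trace $0$ and norm $t$, integral outside $S$. It defines an embedding of $M_t$; fix a point $z_t\in\mathscr X(\overline F)$ invariant under $M_t^\times$. For $t=c^2t_1$ take $y_t=c\sqrt{-t_1}$ and $z_t=z$. For $u\in F_S^\times$ put $\Delta(u)=ux_0U_S\times\prod_{\mathfrak p\notin S}\mathrm M_2(O_{\mathfrak p})$ and
\[
P(t,u)=\sum_{g\in M_t^\times\backslash\{g\,;\;g^{-1}y_tg\in\Delta(u)\}/U}\varphi(z_tg)\in A(M_t),
\qquad Q(t,u)=2\bigl(P(t,u)-\overline{P(t,u)}\bigr)\in E_t(F).
\]

The point $Q(c^2t_1,c)$ has infinite order. Indeed, if $x=g_S^{-1}x_0g_S\in x_0U_S$, then $k=(1+x_0^{-1}x)/2$ lies in $1+\frac12\Lambda$ and satisfies $x_0k=kx$, so $g_S\in M_S^\times k$. Outside $S$, the condition on $g$ is that its conductor divides $c$. By the minimality of $c$, the image of $P(c^2t_1,c)$ in $A(M)\otimes\Q$ is a positive multiple of the nonzero average above. The claim follows because $A(F)$ is finite.

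\medskip\noindent\emph{Step 3: the minimal valuation.}
Let $\ell\notin S\cup\{\fq\}$ be inert in $M_{\pi_0}$, and fix a place of $\overline F$ above it. Let $A_\ell^-$ be the kernel of $\Fr_\ell+1$ on the reduction of $A$. Let $\cC_\ell$ be the set of $t\in\cC$ prime to $\ell$ with $t\sim\pi_0$ in $F_\ell$. For such $t$, the group $E_t(F)$ reduces into $A_\ell^-$. Define $\mu$ to be the least $2$-adic valuation of a nonzero value $r(Q(t,u))$, taken over all $\ell$, all $n$, all homomorphisms $r\colon A_\ell^-\to\Z/2^n$, all $t\in\cC_\ell$ and all $u$.

For $t\in\cC$, Kummer theory attaches to $Q(t,u)$ a homomorphism $G_{F_t}\to T_2E_t$. We claim:
\begin{equation}\label{detect}
\text{if this homomorphism is nonzero modulo $2^n$, then $\mu<n$.}
\end{equation}
The prime $\mathfrak r$ ramifies in $M_{\pi_0}$ but not in $F_t$. As a group is not the union of two proper subgroups, some $\sigma\in G_{F_t}$ is nontrivial on $M_{\pi_0}$ and has nonzero image modulo $2^n$. For $\ell$ with Frobenius close to $\sigma$, we have $t\in\cC_\ell$ and $Q(t,u)\notin2^nA_\ell^-$. This proves \eqref{detect}.

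Inertia at a prime outside $S$ where $t$ has odd valuation gives a central element of $\mathrm{Gal}(F_t/F)$ acting on $T_2E_t$ by $-1$. So $H^1(F_t/F,T_2E_t)$ is killed by $2$, and points of infinite order give nonzero homomorphisms. By Step~2, $\mu$ is finite. From now on, fix $\ell$ and $r$ for which $\mu$ is attained.

Modulo $2$, the value of $r$ on a point with Kummer class $c$ is a linear form in $c(\Fr_\ell)\in E[2]$. We denote it by $\rho(c)$.

\begin{lemma}\label{vanish}
Let $t\in\cC_\ell$. Suppose that $\Sel_2(E_t)$ lies in the span of the torsion classes and at most one further class $c$, which is nontrivial on $G_{F_t}$ and satisfies $\rho(c)=0$. Then $2^{\mu+1}$ divides $r(Q(t,u))$ for all $u$.
\end{lemma}

\begin{proof}
The group $E_t(F)\otimes\Z_2$ is $E[2]$ or $E[2]\oplus\Z_2R$, where $R$ has class $c$. In it, the double $Q(t,u)$ is $0$ or $mR$. By \eqref{detect}, $2^\mu$ divides $m$, and $r(R)$ is even.
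\end{proof}

\noindent\emph{Step 4: reduction modulo $\ell$.}
Let $B'$ be the totally definite quaternion algebra over $F$ which is ramified at $\ell$ and whose finite ad\`eles $\B'$ agree with $\B$ away from $\ell$. Let $\mathscr O$ be the maximal order of $B'_\ell$, let $\Pi$ be its maximal ideal, and put $U'=U^\ell\mathscr O^\times$. We use the following facts (\cite[\S11]{Ca1}, \cite[\S3]{CV}). The curves of maximal level at $\ell$ have good reduction. Their supersingular points form the sets $\mathscr S=B'^\times\backslash\B'^\times/U'$, equivariantly as $U^\ell$ varies. For $t\in\cC_\ell$, the point $z_t$ has supersingular reduction, represented by an element $b\in\B'^\times$ such that $by_tb^{-1}$ agrees away from $\ell$ with an element $x_t\in B'$.

The map $P\mapsto r(2P-2\Fr_\ell P)$ is defined on the points of $A$ over the quadratic extension of the residue field. Extend it to a homomorphism from all geometric points to $\Q/2^n\Z$. Compose with $\varphi$ and lift to a function $\Phi\colon\mathscr S\to\Q$.

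Choose $x_\ell\in\mathscr O$ of trace $0$ and norm $\pi_0$, and put $x'=(x_0,x_\ell)$. For $u=(u_S,u_\ell)\in F_S^\times\times O_\ell^\times$, set
\begin{gather*}
\Delta'(u)=ux'\bigl(U_S\times(1+\Pi)\bigr)\times\prod_{\mathfrak p\notin S\cup\{\ell\}}\mathrm M_2(O_{\mathfrak p}),\\
N(t,u)=\sum_{g\in\mathscr S}\Phi(g)\,\#\{\gamma\in B'\,;\ \Nrd\gamma=t,\ g^{-1}\gamma g\in\Delta'(u)\}.
\end{gather*}
Define $N_0(t,u)$ in the same way, counting only the $\gamma$ of trace $0$. Call $(t,u)$ \emph{compatible} if $t\in O_S$ is totally positive and $t/\Nrd(ux')$ is the square of a unit at the primes of $S\cup\{\ell\}$. This implies $t\in\cC_\ell$, and both sums vanish on other pairs.

The groups $B'^\times\cap gU'g^{-1}$ are central: for $\gamma$ in such a group, $\gamma/\bar\gamma$ is a root of unity, and $U_S$ is torsion-free. By Skolem--Noether, $N_0(t,u)$ is therefore the sum of $\Phi$ over $M_t^\times\backslash\{g\,;\,g^{-1}x_tg\in\Delta'(u)\}/U'$.

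There is a unique $u_\ell$ modulo $\ell$ with $b_\ell^{-1}x_tb_\ell\in u_\ell x_\ell(1+\Pi)$. For this $u_\ell$, the condition on $g_\ell$ is $g_\ell\in F_\ell^\times b_\ell\mathscr O^\times$, while in the sum $P(t,u_S)$ it is $g_\ell\in F_\ell^\times U_\ell$. So $g\mapsto bg$, with $g_\ell$ taken central, matches the two sums, and
\[
N_0(t,u)\equiv r(Q(t,u_S))\pmod{2^n}.
\]
The only other class of $u_\ell$ which can contribute is the opposite one, and $N_0(t,-u)=N_0(t,u)$. In particular all the $N_0(t,u)$ are integers divisible by $2^\mu$.

The set $\Delta'(u)$ is the direct sum of an additive group of scalars and of its own trace $0$ part. Hence $N(t,u)=\sum_mN_0(t-m^2,u)$, with $m$ running over a fractional ideal of $F$. Pairing $m$ with $-m$ gives
\[
N(t,u)\equiv N_0(t,u)\pmod{2^{\mu+1}}.
\]
Call $t$ \emph{optimal} if $N(t,u)\not\equiv0\pmod{2^{\mu+1}}$ for some $u$. Equivalently, $t\in\cC_\ell$ and some $r(Q(t,u_S))$ has valuation $\mu$. Optimal elements exist, and $E_t$ has positive rank when $t$ is optimal. Call a prime ideal optimal if it has an optimal generator. Since $O_S$ is principal, an $S$-unit which is a square at all places of $S$ is a square. So any generator $t\in\cC$ of $\fq O_S$ has $E_t\simeq E$, and \emph{it remains to prove that $\fq$ is optimal}.

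\medskip\noindent\emph{Step 5: Hecke operators.}
Put $U_1=U^\ell(1+\Pi)$ and $Z=F^\times\cap U_1$; note that $-1\notin Z$. By Chevalley's theorem \cite{Ch}, there is an ideal $\fm$, prime to $S$, to $\ell$ and to any given ideal, such that every unit congruent to $1$ modulo $\fm$ lies in $Z^2$.

\begin{lemma}\label{move}
Consider only elements and ideals prime to $\ell\fm$.
\begin{itemize}
\item[(i)] If there is an optimal element, then there is an optimal prime.
\item[(ii)] Let $\pi,\pi'$ be prime elements with $\pi\sim\pi'$ at all places in $S$ or dividing $\ell\fm$. If $\pi$ is optimal, then so is the ideal $\pi'O_S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U_2\subset U_1$ be the subgroup of elements whose reduced norm modulo $\fm$ lies in the image of $Z^2$. We work with operators on the $\Z_2$-valued functions on $B'^\times\backslash\B'^\times/U_2$. Write $\mathsf R(y)$ for right translation by $y$, and $[t]$ for translation by an element of $\prod_{\mathfrak p\mid\fm}\mathrm{GL}_2(O_{\mathfrak p})$ of determinant $t$. Let $\mathsf T(t)$ be the Hecke operator of the ideal $tO_S$, and $\mathsf S(\pi)$ the central translation at the prime $\pi$. These operators commute with each other and with $\mathsf R(ux')$, and $\mathsf S(\pi)\,[\pi^2]\,\mathsf R(\pi_{S\cup\{\ell\}})=1$. For compatible $(t,u)$ put
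\[
\mathsf H(t,u)=\mathsf R(ux')\,[t]\,\mathsf T(t).
\]
Its diagonal entry at $g$ counts, modulo $Z$, the $\gamma\in B'^\times$ such that $g^{-1}\gamma g\in\Delta'(u)$ and $\Nrd(\gamma)/t$ is a unit congruent modulo $\fm$ to an element of $Z^2$. Such a unit lies in $Z^2$, so each class contains exactly one $\gamma$ of norm $t$. Therefore
\[
N(t,u)=\lambda(\mathsf H(t,u)),\qquad\text{where}\quad\lambda(\mathsf H)=\Tr(\Phi\mathsf H)\big/[U':(F^\times\cap U')U_2].
\]
Congruences between operators will be taken modulo a power of $2$ large enough to determine $\lambda$ modulo $2^{\mu+1}$.

The Hecke operators are simultaneously diagonalisable. Each system of eigenvalues has a two-dimensional $2$-adic Galois representation, by Jacquet--Langlands and \cite{Ca2,Ta}, or by class field theory for characters of the norm. So there are continuous operator-valued functions $\tr,\det$ on $G_F$ with $\tr\Fr_\pi=\mathsf T(\pi)$, $\det\Fr_\pi=|O_S/\pi|\,\mathsf S(\pi)$ and
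\begin{equation}\label{trace}
\tr(g_1)\tr(g_2)=\tr(g_1g_2)+\det(g_2)\tr(g_1g_2^{-1}).
\end{equation}

Write $t\approx t'$ if $t/t'$ is totally positive, congruent to $1$ modulo $\fm$, and the square of a unit at the primes of $S\cup\{\ell\}$. Choose a finite quotient $\cG$ of $G_F$, unramified outside $S$ and $\ell\fm$, through which factor $\alpha$, the reductions of $\tr$ and $\det$, and the map to the ray class group defined by $\approx$. Suppose that $g,h\in\cG$ and that $gh^2$ has the ray class of $t$. Choose prime elements $\pi,\varpi$ with Frobenius $g,h$ and $\pi\varpi^2\approx t$. Then $(\pi,u/\varpi)$ is compatible and
\begin{equation}\label{merge}
\mathsf R(ux')\,[t]\det(h)\tr(g)\equiv|O_S/\varpi|\;\mathsf H(\pi,u/\varpi).
\end{equation}
Similarly, two primes with the same Frobenius in $\cG$ have generators with congruent operators $\mathsf H$. So optimality of a prime depends only on its Frobenius.

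(i) Let $t$ be optimal. As $tO_S$ is not a square, $\mathsf T(t)$ is a combination of monomials in the $\mathsf T(\pi)$ and $\mathsf S(\pi)$, each containing some $\mathsf T(\pi)$. By \eqref{trace} it is a combination of terms $\det(h)\tr(g)$ with $gh^2$ in the ray class of $t$. Now apply $\lambda$ to \eqref{merge}.

(ii) Let $x\in\cG$ be the Frobenius of $\pi$, so that $\alpha(x)=0$ by \eqref{selprime}. Take any $g_2\in\cG$ with $m=\alpha(g_2)\ne0$. We show that primes with Frobenius $xg_2^{-2}$ are optimal.

Choose a prime element $\pi_1\notin\fq O_S$ with Frobenius $g_1=xg_2^{-1}$, and let $\sigma_1$ generate tame inertia at $\pi_1$. Define $W_1$ like $W$, but allowing ramification at $\pi_1$. Pairing $c\in W_1$ with $\alpha$ gives $c(\sigma_1)\in\langle m\rangle$. Thus $W_1=\langle\alpha\rangle$, or $W_1=\langle\alpha,c_1\rangle$ with $c_1(\sigma_1)=m$.

We have $\rho(\alpha)=1$. Indeed, $\alpha$ is nontrivial on $G_{F_\pi}$, since $F_\pi/F(E[2^\infty])$ is trivial or ramified at a prime where $\alpha$ is not. If $\rho(\alpha)$ were $0$, then \eqref{selprime} and Lemma~\ref{vanish} would contradict the optimality of $\pi$. So, adding $\alpha$ if necessary, we may assume $\rho(c_1)=0$.

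Multiplying a lift of $g_2$ by $\sigma_1$ changes its value under $c_1$. Hence we can choose a further prime element $\pi_2\notin\fq O_S$ with Frobenius $g_2$ such that $t=\pi_1\pi_2\approx\pi$ and, if $c_1$ exists, $(c_1+\alpha)(\Fr_{\pi_2})\ne0$. Up to a torsion class, an element of $\Sel_2(E_t)$ lies in $W_1$ and is trivial at $\pi_2$. This excludes $\alpha$ and $c_1+\alpha$. Moreover $c_1$ is nontrivial on $G_{F_t}$, which contains $\sigma_1\sigma_2$ for $\sigma_2$ a generator of tame inertia at $\pi_2$. By Lemma~\ref{vanish}, $t$ is not optimal. Now \eqref{trace} and \eqref{merge} give, for $u$ compatible with $\pi$,
\[
0\equiv N(t,u)\equiv N(\pi,u)+|O_S/\pi_2|\,N(\pi_3,u/\pi_2)\pmod{2^{\mu+1}},
\]
where $\pi_3$ has Frobenius $g_1g_2^{-1}=xg_2^{-2}$. So $\pi_3$ is optimal.

The set of optimal Frobenius elements is thus stable under the normal subgroup generated by the $g^2$ with $\alpha(g)\neq0$. In the quotient, every element outside $\ker\alpha$ is an involution, and hence acts on $\ker\alpha$ by inversion. As $\alpha$ is surjective, we can find $g,g',gg'$ all outside $\ker\alpha$. Inversion is therefore trivial, and the quotient has exponent $2$. By reciprocity, the Frobenius elements of $\pi$ and $\pi'$ agree in this quotient.
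\end{proof}

Take $\fm$ prime to $\fq$ and to some optimal element. By (i) there is an optimal prime element $\pi$ prime to $\fm$. Take a second such modulus $\fm'$, prime to $\fm\fq$. Choose a prime element $\pi'$, prime to $\ell\fm\fm'$, with $\pi'\sim\pi$ at $S$ and $\ell\fm$, and $\pi'\sim\pi_0$ at $\fm'$. By (ii) for $\fm$, the ideal $\pi'O_S$ is optimal; its optimal generator differs from $\pi'$ by a square. By (ii) for $\fm'$, the prime $\fq$ is optimal. This proves Theorem~\ref{conv}.\qed

\section{Del Pezzo surfaces of degree $4$}

Let $h=(t-t_0)P_1P_2\in K[t]$ be separable, with $P_1,P_2$ monic quadratic, and let $\tau\in(K[t]/h)^\times$. The condition that $\tau z^2$ be represented by a polynomial $G$ of degree at most $2$ defines a del Pezzo surface $Y\subset\P(K[t]/h)$ of degree~$4$.

One involution of $\P^1$ exchanges the two roots of $P_1$ and also the two roots of $P_2$. Let $a$ be the image of $t_0$ under it, so that
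\begin{equation}\label{adef}
P_1(a)/P_2(a)=P_1(t_0)/P_2(t_0).
\end{equation}
Assume $a\neq t_0,\infty$. We call the roots of $(t-a)h$ \emph{the six points}. Extend $\tau$ to $K[t]/(t-a)h$ by letting $\tau(a)$ be the norm of $\tau$. Let $\cK$ be the variety of invertible $z$ in this algebra for which $\tau z^2$ has degree at most $2$. It is smooth and geometrically integral, being the cone over an open subset of a Kummer surface. It has a point exactly when some $G$ of degree at most $2$ satisfies $G\sim\tau$ at the six points.

Let $\nu_i$ be the norm of $\tau$ from $K[t]/P_i$. If we move $t_0,a$ to $0,\infty$, then $P_i$ becomes $t^2-b_it+D$, with $D\sim\Res(P_1,P_2)$ and $D_i:=b_i^2-4D\sim\disc P_i$. Put $K'=K(\sqrt D)$ and
\[
E\colon\ y^2=(x-b_1)(x-b_2)(x+2\sqrt D).
\]
When $K$ is a number field, we say that $(\star)$ holds if:
\begin{itemize}
\item[(a)] $\cK$ has a point in every completion of $K$;
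\item[(b)] for $i=1,2$ there is an odd place $v_i$ at which $\tau$ is a constant times a square, $b_1,b_2$ are integral, $D$ is the square of a unit, $b_1-b_2$ and $D_{3-i}$ are units, and $v_i(D_i)=1$;
\item[(c)] the classes $(\nu_1,D)$, $(\nu_2,D)$, $(\nu_1\nu_2,D)$, $(\nu_1,D_2)$, $(\nu_2,D_1)$ are nonzero, and $(\nu_1,\nu_2)$ is nonzero at some odd place split in $K'$;
\item[(d)] $E[5]$ is irreducible over $K'$.
\end{itemize}
Rescaling $t$ twists $E$. By weak approximation it is enough to check (b) after a local rescaling.

\begin{theorem}\label{dp}
Assume $(\star)$. If $K'$ is totally real, or if $\Sha(E^d/K')[2^\infty]$ is finite for all $d\in K^\times$, then $Y(K)\neq\varnothing$.
\end{theorem}

The link between $Y$ and Kummer surfaces is studied in \cite{Sk}. Morgan and Skorobogatov \cite{MS} use it to prove conditional Hasse principles for many such surfaces. Our choice of $a$ makes the genus $2$ curve bielliptic, so that only elliptic curves are involved. Over $\Q$, Colliot-Th\'el\`ene and Skorobogatov \cite{CS} have deduced from \cite{OA} the Hasse principle for some diagonal and partially diagonal surfaces.

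\begin{proof}
Let $J$ be the Jacobian of $y^2=t(t^2-b_1t+D)(t^2-b_2t+D)$. In the original coordinate, $H^1(K,J[2])$ is the kernel of the norm on the square classes of $K[t]/h$. A divisor of degree $2$ lying over $G=0$, with $G$ prime to $(t-a)h$, has Kummer class $G/G(a)$ on every twist \cite[Ch.~6]{CF}. Put $\xi=\tau(a)\tau\in H^1(K,J[2])$. The $2$-covering of $J^d$ defined by $\xi$ has a rational map to $Y$. By the Lang--Nishimura lemma, it suffices to find $d$ such that $\xi$ comes from $J^d(K)$.

By (a), over each $K_v$ there is a separable quadratic $G\sim\tau$. The norm of $(t-a)h$ from $K_v[t]/G$ is then a square, so this element is a constant times a square. Hence we can choose $d_v\in K_v^\times$ such that $\xi$ comes from $J^{d_v}(K_v)$. We take $d_{v_i}$ to be a unit, and $d_v=1$ outside a finite set $S$ containing all infinite, dyadic and bad places.

\medskip\noindent\emph{Two Selmer groups.}
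Identify $H^1(\,\cdot\,,E[2])$ with pairs $s=(s_1,s_2)$ of square classes, so that the Kummer map of $E^d$ is $(d(x-b_2),d(x-b_1))$. The cup product is $(s_1,s_2')+(s_2,s_1')$. Let $\mathscr A_v\subset(K_v^\times/K_v^{\times2})^2$ consist of the classes which restrict into the Kummer image of $E^{d_v}(K'\otimes K_v)$. Its orthogonal complement $\mathscr A_v^\perp$ is the corestriction of that image. Let $\fS$ and $\fS^*$ be the Selmer groups defined by the $\mathscr A_v$ and the $\mathscr A_v^\perp$.

The map $x=t+D/t$ from the genus $2$ curve to $E$ gives isogenies $\psi\colon J\to R=R_{K'/K}E$ and $\phi\colon R\to J$ with $\psi\phi=2$. The pull-back of $(b_{3-i},0)$ is the point $[P_i]\in J[2]$ defined by the roots of $P_i$. This has two consequences. First, $\psi_*\xi$ is the restriction of $\nu=(\nu_1,\nu_2)$. Second, $\phi\colon R[2]\to\ker\psi$ is the sum map $\mathrm{Ind}\,E[2]\to E[2]$, so $\psi$-descent is the corestriction of the Kummer map of $E$. The torsion classes of $E^d$ have corestrictions spanned by $(D_2,1)$ and $(1,D_1)$. Thus
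\[
\fS\supset\fS_0=\langle(D,1),(1,D),\nu\rangle,\qquad\fS^*\supset\fS_0^*=\langle(D_2,1),(1,D_1)\rangle.
\]

At $v_i$, for either unit class $d_{v_i}$, we have
\begin{equation}\label{atvi}
\mathscr A_{v_i}^\perp=\{s\,;\ v_i(s_i)\text{ is even}\},\qquad\text{and hence}\quad\mathscr A_{v_i}\subset H^1_{\rm ur}.
\end{equation}
Indeed, $E$ has good reduction at one of the two places above $v_i$, so $\mathscr A_{v_i}^\perp$ contains $H^1_{\rm ur}$ as well as $\fS_0^*$. On the other hand $x-b_{3-i}$ always has even valuation, since $b_{3-i}$ reduces to a simple root.

The classes $D,D_1,D_2,\nu_1,\nu_2$ are independent modulo squares. By (b) no relation involves a $D_i$, and (c) excludes the other relations because $(D,D_i)=0$.

\medskip\noindent\emph{Making them minimal.}
Let $q\notin S$ be a prime at which $\xi$ is trivial, and replace $d_q$ by a uniformiser. By \S1 the local conditions become the following.
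\begin{itemize}
\item[(0)] If $D,D_1,D_2$ are nonsquares at $q$, then $\mathscr A_q=H^1_{\rm ur}$, as before.
\item[(I)] If $D$ is a square and $D_1,D_2$ are not, then $\mathscr A_q=0$.
\item[(II$_i$)] If $D_{3-i}$ is a square and $D,D_i$ are not, then $\mathscr A_q^\perp=\{s\in H^1_{\rm ur}\,;\,s_i=1\}$.
\end{itemize}
For (0) and (II$_i$), note that $\mathscr A_q^\perp$ is the image of $\fS_0^*$. For (I), orthogonality to $\fS_0^*$ gives $\mathscr A_q\subset H^1_{\rm ur}$, and the Kummer image meets $H^1_{\rm ur}$ trivially.

The class $\xi$ is trivial at $q$ when its components $\xi_j\in K[t]/P_j$ are. If $D_j$ is a nonsquare at $q$, then $\xi_j$ is trivial there exactly when $\nu_j$ is a square. The Galois closure of $\sqrt{\xi_j}$ is dihedral of order $8$, with maximal abelian subfield $K(\sqrt{D_j},\sqrt{\nu_j})$. So by Chebotarev's theorem, a given square class is nontrivial at some prime of type (I) unless it lies in $\langle D,D_1D_2,\nu_1,\nu_2\rangle$. It is nontrivial at some prime of type (II$_i$) unless it lies in $\langle D_{3-i},DD_i,\nu_1,\nu_2\rangle$.

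Suppose that $s\in\fS$ is trivial at all primes of type (I). By \eqref{atvi} we may assume, modulo $\fS_0$, that $s_1,s_2\in\langle\nu_1,\nu_2\rangle$. Orthogonality to $\fS_0^*$ at every place gives $(s_i,D_i)=0$. As $(\nu_i,D_i)=0$, condition (c) forces $s_i\in\langle\nu_i\rangle$. Over $K'$ the classes $s$ and $\nu$ are everywhere orthogonal, so the last part of (c) excludes $(\nu_1,1)$ and $(1,\nu_2)$. Hence $s\in\fS_0$. Finitely many primes of type (I) therefore achieve $\fS=\fS_0$.

Suppose next that $s\in\fS^*$ has $s_i$ trivial at all primes of type (II$_i$), for $i=1,2$. By \eqref{atvi} we may assume, modulo $\fS_0^*$, that $s_i\in\langle\nu_1,\nu_2\rangle$. Orthogonality to $\fS_0$ gives $(s_i,D)=0$, so $s$ is trivial by (c). Thus, as long as $\fS^*\ne\fS_0^*$, a prime of type (II$_i$) lowers $\dim\fS^*$ by one. Only one dimension of local conditions has changed, so $\fS$ is unchanged by Poitou--Tate duality. We arrive at $\fS=\fS_0$ and $\fS^*=\fS_0^*$. Add all the primes used to $S$.

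\medskip\noindent\emph{A global twist.}
For square classes $c$ of even valuation outside $S$, put $\chi(c)=\sum_v(d_v,c)_v$. If $\kappa_i$ is the Kummer class of $[P_i]$ on $J$, its Kummer class on $J^d$ is $\kappa_i+(d)[P_i]$. Pairing with $\xi$ gives $(d_v,\nu_i)_v=\mathrm{inv}_v(\xi\cup\kappa_i)$, so $\chi(\nu_i)=0$. By \eqref{atvi} we may multiply $d_{v_i}$ by a unit so that $\chi(DD_i)=0$.

Then $\chi$ is the sum of the Frobenius characters of one or two primes of type (0). By class field theory there is $d\in K^\times$ with $d\sim d_v$ on $S$, whose valuation outside $S$ is odd exactly at these primes. The groups $\fS$ and $\fS^*$ are unchanged.

A class in $\Sel_2(E^d/K')$ has trivial corestriction after adding a torsion class, and is then the restriction of an element of $\fS$. So $\Sel_2(E^d/K')$ is generated by the torsion classes and the restriction $\alpha$ of $\nu$. If $\Sha(E^d/K')[2]=0$, the class of $\xi$ in $\Sha(J^d)$ is killed by $\psi$. It is then zero, because the $\psi$-Selmer group $\fS_0^*$ comes from rational points, and the theorem follows. When $\Sha(E^d/K')[2^\infty]$ is finite, the Cassels pairing gives this vanishing.

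\medskip\noindent\emph{The totally real case.}
We check the hypotheses of Theorem~\ref{conv}, with $\fq$ above a prime of type (0) dividing $d$. The class $\alpha$ is unramified at $\fq$, and it is surjective since $D,\nu_1,\nu_2$ are independent.

At one place above each $v_i$, the curve $E^d$ has reduction of type $I_2$. Together with (d), this shows that the image of Galois modulo $5$ contains $\mathrm{SL}_2(\mathbf F_5)$. Hence $E^d[5]$ is absolutely irreducible over $K'(\zeta_5)$, which implies that $E^d$ is modular \cite[Theorem~3]{FLS}.

The inertia groups at these two places fix lines of $T_2E^d$ that are distinct modulo $2$. In a suitable basis they act through $\left(\begin{smallmatrix}1&2\Z_2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2\Z_2&1\end{smallmatrix}\right)$. Inertia at $\fq$ acts through $\pm1$. All three lie in $\ker\alpha$, so the image of $\ker\alpha$ contains the level $2$ congruence subgroup of $\mathrm{SL}_2(\Z_2)$. By (c), there is an inertia element $\sigma$ at an odd place with $\alpha(\sigma)\neq0$. It acts through that subgroup. Multiplying $\sigma$ by an element of $\ker\alpha$, we see that $\alpha$ is nontrivial on $G_{K'(E^d[2^\infty])}$.
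\end{proof}

\section{Smooth intersections of two quadrics in $\P^n_k$ for $n\geq5$}

We now prove Theorem~\ref{main}. Its conclusion is known over all number fields for $n\geq8$ (Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}), for $n=7$ (Heath-Brown \cite{HB}) and for $n=6$ (Wei \cite{We}). These cases also follow from $n=5$ by the fibration method, as in \cite{W2}. For $n=5$, Morgan and Skorobogatov \cite{MS} replaced the two hypotheses of \cite{W1} by the finiteness of Tate--Shafarevich groups of Jacobians of genus $2$ curves.

Let $n=5$. By the theorems of Amer--Brumer \cite{Br} and Springer, it is enough to find a point of $X$ over an extension of odd degree.

\medskip\noindent\textbf{A family of hyperplane sections.}
There are a monic separable sextic $f$, with roots $\theta_1,\dots,\theta_6$, and a unit $\delta$ of $L=k[t]/f=k[\theta]$, such that $X\subset\P(L)$ is given by $\Tr(\theta^i\delta x^2/f'(\theta))=0$ for $i=0,1$ (see \cite{MS}). Equivalently, $\delta x^2$ has degree at most $3$ in $\theta$.

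Let $\cU$ be the variety of triples $(p,g,y)$ such that $p,g$ are monic of degrees $2,3$, the product $fpg$ is separable, $y\in\P(L)$, and $g(\theta)$ is proportional to $\delta y^2p(\theta)$. Each root $t_0$ of $g$ gives data as in \S3:
\[
h=pg,\qquad P_1=p,\qquad P_2=g/(t-t_0),\qquad\tau=f\bmod h.
\]
We shrink $\cU$ so that $a\neq t_0,\infty$ for all three roots. Note that $\tau(a)=\prod_jh(\theta_j)\sim\varepsilon:=N_{L/k}(\delta)$.

For general $y$, the six linear equations $g(\theta)=\delta y^2p(\theta)$ determine the pair $(p,g)$ up to a scalar. Thus $\cU$ is an open subset of $\P(L)=\P^5$. Let $V\to\cU$ be the triple cover given by the choice of $t_0$. Over $\overline k$, it is obtained from the variety of $(t_0,P_1,P_2)$ by extracting square roots of the five independent functions $h(\theta_j)/h(\theta_6)$. So $V$ is geometrically integral. Let $\cW\to\cU$ be the Weil restriction of $\cK\to V$. It is smooth, with geometrically integral fibres.

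The surfaces $Y$ map to $X$. Indeed, write $h(\theta)=c\delta y'^2$ with $c$ a constant. If $fz^2\equiv G\pmod h$, let $P$ be the remainder of $fz$ modulo $h$. The residue theorem for $t^iP^2/(fh)$, $i=0,1$, shows that $x=P(\theta)/(\delta y')$ lies on $X$. It therefore suffices to find a closed point of odd degree on $V$ to which Theorem~\ref{dp} applies.

\medskip\noindent\textbf{Degenerations.}
Recall that every field has a regular extension which is pseudo-algebraically closed (PAC), and that finite extensions of PAC fields are PAC.

\begin{lemma}\label{crit}
Let $\kappa$ be PAC, and consider a point of $V$ over $\kappa((s))$ whose six points are integral. Suppose that $\tau\sim l\varphi$ at the six points, where $\deg l\leq1$ and $\varphi$ is an integral polynomial with unit values there. Then the fibre of $\cK$ has a point. If $l=t-a$, no condition is needed at $a$.
\end{lemma}

\begin{proof}
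Consider the linear polynomials $l'$ over $\kappa$, together with a nonzero square root of $l'/\varphi$ at each of the distinct reductions of the six points. They form a geometrically integral variety. Lift a $\kappa$-point and put $G=ll'$. If $l=t-a$, move its root slightly to give $G(a)$ the required square class.
\end{proof}

Let $\Delta$ be a prime divisor of $\P^5$, with completed local field $\kappa((s))$. We say that a finite extension $\kappa'/\kappa$ \emph{splits} $\Delta$ if the generic fibre of $\cW$ has a point over $\kappa''((s))$ for every PAC field $\kappa''\supset\kappa'$. Our conditions can be written with binary forms, so we may change the coordinate $t$ and assume that no relevant point reduces to $\infty$.

Suppose first that $p$ is prime to $f$ on $\Delta$. Then $\Delta$ is generically finite over a divisor in the space of $(p,g)$. Moreover $p,g$ are coprime on $\Delta$, since quotients of a quadratic by a linear polynomial depend on only three projective parameters. If the roots of $p$ are moved to $0,\infty$, then $a=t_1t_2/t_0$, where $t_0,t_1,t_2$ are the roots of $g$. So at most one of the following occurs, and Lemma~\ref{crit} applies with $l=1$.
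\begin{itemize}
\item $g$ has a double root; call this divisor $\Delta_g$. If $t_0$ reduces to the double root, then $a$ reduces to the simple root $r$. As $\varepsilon f(r)\sim\nu_1$, the field $\kappa(\sqrt{\nu_1})$ splits $\Delta_g$.
\item $a=t_0$ for one root $t_0$; call this divisor $\Delta_a$. It is split by $\kappa(\sqrt{\varepsilon f(t_0)})$.
\item $p$ has a double root, or $g(\theta_j)=0$, or there is no coincidence. In the second case $g(\theta_j)$ has even valuation. Such a divisor is split by $\kappa$.
\end{itemize}
The divisors $\Delta_g$ and $\Delta_a$ are geometrically irreducible. Indeed, they lie over irreducible divisors on which each $h(\theta_j)$ has a simple zero not shared by the others. The functions $\disc g$ and $a-t_0$ are uniformisers along them.

Suppose now that $p(\theta_1)=0$ on $\Delta$, say. Then $g(\theta_1)=0$ too. Let $\Delta_f$ be the union of these divisors, over all $\theta_j$. Write $p=(t-r_1)(t-r)$ and $g=(t-r_2)q$, where $r_1,r_2$ reduce to $\theta_1$. On $\Delta$ the coordinates $\delta_jy_j^2$ are proportional to
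\[
\eta=\frac{r_2-\theta_1}{r_1-\theta_1}\cdot\frac{q(\theta_1)}{\theta_1-r}\quad(j=1),\qquad\frac{q(\theta_j)}{\theta_j-r}\quad(j\neq1).
\]
So $\Delta$ is generically \'etale over the exceptional divisor of the blow-up of $r_1=r_2=\theta_1$, and $r_1-\theta_1$, $r_2-\theta_1$, $r_1-r_2$ are uniformisers.

A quotient of coprime polynomials of degrees $2$ and $1$ is determined by four values, also to first order. Hence $(\eta,q,r)$ are \'etale coordinates on the smooth locus of $\Delta_f$ at the generic points of the three divisors
\[
Z_1\colon r=\theta_1,\qquad Z_2\colon q(\theta_1)=0,\qquad Z_3\colon\disc q=0.
\]

For $t_0=r_2$, the point $a$ reduces to $r$. Lemma~\ref{crit} applies with $l=t-\theta_1$ once $\varepsilon f(r)$ is a square. For $q=(t-t_0)(t-t_0')$, the point $a$ reduces to $\theta_1$. By \eqref{adef}, the ratio $(a-r_2)/(a-r_1)$ reduces to $(\theta_1-r)(t_0-t_0')/((\theta_1-t_0')(t_0-r))\ne1$. So the two elements $f(r_i)/(r_i-a)$ are units, and their ratio has the square class of
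\[
\omega=\eta\,(\theta_1-t_0)(t_0-t_0')(t_0-r)\in\kappa[t]/q.
\]
Lemma~\ref{crit} applies with $l=t-a$ once $\omega$ is a square.

Thus $\Delta$ is split by the algebra $\kappa'$ of degree $8$ which parametrises a square root of $\varepsilon f(r)$ and a square root of $\omega$. Inertia at $Z_1$ changes only the sign of the first. Inertia at $Z_2$ changes only the sign of one component of the second, and Galois exchanges the two components. These inertia groups and their conjugates therefore act transitively on the eight points. So $\kappa'$ is a field, and
\begin{equation}\label{killed}
\text{a character of $G_\kappa$ which is unramified at $Z_1,Z_2$ and trivial over $\kappa'$ is trivial.}
\end{equation}

\begin{lemma}\label{brauer}
If the pull-back of $\beta\in\Br k(\P^5)$ to $k(\cW)$ is unramified, then it comes from $\Br k$.
\end{lemma}

\begin{proof}
The residue of $\beta$ along a divisor dies in any field that splits the divisor.

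Put $H=(t-a)h$. The form $\Tr(\tau z^2/H'(t))$ of rank $6$ over $k(V)$ has trivial signed discriminant. A point $z$ of $\cK$ gives the totally isotropic plane $\langle z,tz\rangle$, and so makes the form hyperbolic. Hence the corestriction $\beta_0\in\Br k(\P^5)$ of its Clifford invariant dies in $k(\cW)$. Where $a=t_0$, the second residue form is similar to $\langle\varepsilon,-f(t_0)\rangle$. So $\beta_0$ has residue $\varepsilon f(t_0)$ along $\Delta_a$. Subtracting $\beta_0$ if necessary, we may assume that $\beta$ is unramified along $\Delta_a$.

For some $m\in\{0,1\}$, the class $\beta'=\beta-m(\nu_1,\disc g)$ is then unramified outside $\Delta_f$. By purity, its residues are unramified on the smooth locus of $\Delta_f$, hence at $Z_1,Z_2,Z_3$. On each component we have $\partial\beta=\partial\beta'+m(\disc q)$. This is unramified at $Z_1,Z_2$, so it vanishes by \eqref{killed}. Looking at $Z_3$ gives $m=0$. Thus $\beta\in\Br\P^5=\Br k$.
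\end{proof}

\noindent\textbf{Local points.}

\begin{lemma}\label{local}
Let $F\supset k$ be a local field. Suppose that for some $x\in X(F)$ the cubic $\delta x^2$ is separable of degree $3$, is prime to $f$, and has a root in $F$. Then $\cW(F)\neq\varnothing$. If $F=\mathbf R$, there is a point at which $g$ has three real roots and $D>0$ for each of them.
\end{lemma}

\begin{proof}
After a translation, the cubic is proportional to $tp_0$ with $p_0$ monic. Put $c=f(0)$ and $\nu=\Res(p_0,f)$, so that $\varepsilon\sim c\nu$. If $p_0$ splits, the three choices of the root give three values of $\nu$ whose product is a square. We take $h=p_0h_0$, where $h_0$ is a monic cubic with all its roots near $0$. Then $h(\theta)\in\delta F^\times L_F^{\times2}$.

Choose a linear $l$ with $tl\sim f$ modulo $p_0$. Up to squares, $\lambda=c\,l(0)$ runs through the nonzero values of a binary form of signed discriminant $\nu$; fix one value $\lambda_0$. For $x$ near $0$, the polynomial $G=(t-x)l$ satisfies $G\sim\tau$ at the roots of $p_0$. If $a$ is near $0$, then $G$ gives a point of $\cK$ provided that
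\begin{equation}\label{cluster}
r-x\sim\lambda\ \text{ for all roots $r$ of $h_0$},\qquad a-x\sim\nu\lambda.
\end{equation}

If $F$ is archimedean, we can choose the root so that $\nu$ is a square. Take $p=p_0$ and $g=h_0$ split, with roots much smaller than $x$, and $-x\sim\lambda_0$. Then \eqref{cluster} holds and $D$ is close to $p_0(0)^2$.

Let $F$ be nonarchimedean. Take $h_0=(t-z)(t^2-ew^2)$ with $|w|\ll|z|\ll1$, and $z=\lambda_0(u^2-\nu v^2)/2$. Here $e,u,v\in F^\times$ are chosen so that $2(u^2+\nu v^2)\sim1$ or $e$. This is possible whenever
\begin{equation}\label{econd}
(2,-\nu)=0\quad\text{or}\quad(2e,-\nu)=0.
\end{equation}
For $t_0=z$ and the pairs $p_0$, $t^2-ew^2$, the ratio $a/z$ is close to $-1$. Then \eqref{cluster} holds with $\lambda=\lambda_0$ and $x=-\lambda_0(u^2+\nu v^2)/2$.

We shall take either $g=h_0$ or $g=(t-z)p_0$, in such a way that the other roots of $g$ generate a quadratic field extension $F'$. Over $F'$ the binary form represents every element of $F^\times$, so we may use $\lambda=-z$. By \eqref{adef}, to leading order,
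\[
z-a=2w\sqrt e\quad(g=h_0,\ t_0=w\sqrt e),\qquad z-a=z^2(t_0-t_0')/p_0(0)\quad(p_0=(t-t_0)(t-t_0')).
\]
In both cases $|z-a|\ll|z|$. So \eqref{cluster} has a solution $x$ very near $z$ as soon as $(z-a)/\lambda$ is a norm from $F'(\sqrt\nu)$. Corestriction is injective on Brauer groups of local fields, and $(\nu,\disc p_0)=0$. The condition is therefore $(\nu,-e)=0$ in the first case, and $(\nu,-1)=0$ in the second.

It remains to choose $e$.
\begin{itemize}
\item If $(2,\nu)=0$, take $g=h_0$ and any nonsquare $e$ with $(\nu,-e)=0$. When $p_0$ splits, some choice of the root puts us in this case.
\item If $(\nu,-1)\ne0$, then $\nu\not\sim1$ and $\nu\not\sim-\nu$. So there is $e$ with $(2e,-\nu)=(\nu,-e)=0$, and it is not a square. Take $g=h_0$.
\item If $(\nu,-1)=0$ and $p_0$ is irreducible, take $g=(t-z)p_0$ and $e=2$.
\end{itemize}
In each case \eqref{econd} holds.
\end{proof}

The variety $\cW$ has points at all places outside a finite set. At each finite place $v$ of this set, choose a general point of $X(k_v)$, with cubic $g_v$. There is a cubic extension of $k$, split at the real places, whose completion at these $v$ is $k_v[t]/g_v$. Replace $k$ by it. By Lemma~\ref{local}, \emph{$\cW$ now has a point in every completion of $k$}.

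\begin{lemma}\label{aux}
Each of the requirements in {\rm(b)}, {\rm(c)}, {\rm(d)} holds over $k_v$ at some point of $(\cW\times_{\cU}V)(k_v)$, for infinitely many $v$. For infinitely many $v$, the cubic $g$ is irreducible at some point of $\cW(k_v)$.
\end{lemma}

\begin{proof}
Fix $t_1\in k$ with $f(t_1)\neq0$. Let $v$ split in the field $k^\sharp$ generated by the $\theta_j$, $\sqrt{\delta_j}$ and $\sqrt{\theta_j-t_1}$. An affine map moves the roots of any pair $(p,g)$ over $k_v$ close to $t_1$. A general pair then lifts to $\cU(k_v)$, and the constant $G=f(t_1)$ gives a point of $\cW$. This settles (b) and the last assertion. It also realises, up to twist, any general elliptic curve over $k_v$ with rational $2$-torsion as $E$. By Hilbert irreducibility, some Legendre curve over $k^\sharp$ has Galois image modulo $5$ containing $\mathrm{SL}_2(\mathbf F_5)$. Places where Frobenius is an element of order $3$ in $\mathrm{SL}_2(\mathbf F_5)$ give (d).

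For (c) we use \cite[Th.~2.1.1]{Ha}: a Brauer class on a smooth geometrically integral variety which does not extend to a smooth compactification takes a nonzero value over infinitely many $k_v$. It suffices to find points over fields $\kappa''((s))$ at which our classes have nonzero residue. Below, $\kappa''$ is a regular PAC extension of $\kappa'$.

Take first the point above a component of $\Delta_f$ with $t_0=r_2$. There $\nu_1$ is a uniformiser and $\nu_2$ is a unit. In $\kappa'$ we have $D_2=\disc q$ and $D=q(\theta_1)q(r)\sim-D_2N(\omega)\sim-D_2$. These are nonsquares by \eqref{killed}. This deals with $(\nu_1,D)$, $(\nu_1\nu_2,D)$ and $(\nu_1,D_2)$.

Next let $r$ and the coefficients of $p$ be indeterminates over $\overline k$. Let $\kappa'$ be obtained by adjoining all the $\sqrt{\theta_j-r}$, and the $\sqrt{p(\theta_j)}$ for $j\ne1$. Put
\[
t_0=\theta_1+s,\qquad P_2=(t-r)(t-\theta_1-p(\theta_1)s).
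\]
All the $h(\theta_j)$ are squares, so this defines a point of $V$. For each root of $g$, the point $a$ reduces to $r$ or to a new point, and $\varepsilon f(r)$ is a square. So Lemma~\ref{crit} applies with $l=t-\theta_1$. Now $\nu_2$ is a uniformiser, while $\nu_1\sim p(\theta_1)$, $D\sim p(\theta_1)p(r)$ and $D_1$ are independent square classes of $\kappa'$. This deals with $(\nu_2,D)$ and $(\nu_2,D_1)$, and with $(\nu_1,\nu_2)$ on the double cover defined by $\sqrt D$.
\end{proof}

\noindent\textbf{A fibre of odd degree.}
The next statement is a form of the fibration method for zero-cycles \cite{Sa,Ha,HW}. We include a proof because we need to control the real places.

\begin{proposition}\label{fib}
Let $S$ be a finite set of places. For $v\in S$, let $\Omega_v$ be a nonempty open subset of the image of $\cW(k_v)$ in $\cU(k_v)$. There is a closed point $u\in\cU$ of odd degree such that every $v\in S$ splits completely in $k(u)$, the resulting $k_v$-points lie in $\Omega_v$, and $\cW_u$ has a point in every completion of $k(u)$.
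\end{proposition}

\begin{proof}
Fix $O\in\cU(k)$. Enlarge $S$ to contain the infinite places and those where $\cW_O$ has no point. Parametrise the lines through $O$ by $b\in\mathbf A^4$, with a coordinate $x$ on each line such that $O$ is $x=\infty$.

On the generic line, let $m_i$ be the closed points outside $\cU$, and let $x_i$ be the value of $x$ at $m_i$. Every divisor is split by some finite extension, so over this line $\cW$ extends to a smooth surjective morphism to $\P^1$. Choose a finite Galois extension $L_i$ of the residue field of $m_i$ over which the fibre at $m_i$ has a point. For each family $\chi$ of characters $\chi_i$ of these Galois groups with $\sum\cores\chi_i=0$, put
\[
\beta_\chi=\sum_i\cores(\chi_i,x-x_i)\in\Br k(\P^5).
\]
These classes are finite in number and vanish at $x=\infty$. By Lemma~\ref{brauer} and Harari's formal lemma \cite[Cor.~2.6.1]{Ha}, we may enlarge $S$ and find points $(b_v,x_v)$, $v\in S$, in the image of $\cW(k_v)$ and in the given $\Omega_v$, with $\sum_{v\in S}\mathrm{inv}_v\beta_\chi(b_v,x_v)=0$ for all $\chi$. By Hilbert irreducibility, choose $b\in\mathbf A^4(k)$ close to the $b_v$ at which the $m_i$, the $L_i$ and the Galois closure of their compositum specialise to fields. From now on we work on this line.

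Enlarge $S$ again so that everything has good reduction outside $S$. At the new places take $x_v$ near $\infty$, which preserves the preceding conditions. By the Lang--Weil estimates and Hensel's lemma, we may assume the following for every finite extension of $k_v$, $v\notin S$. The fibre at $x\in\cU$ has a point unless $x$ meets some $m_i$ at a prime of $k(m_i)$ which does not split completely in~$L_i$.

The map $\chi\mapsto\sum_{v\in S}\sum_i\mathrm{inv}_v\cores(\chi_i,x_v-x_i)$, now defined on all families $\chi$, factors through $\sum\cores\chi_i$. So it is given by evaluation of this character at an element of $G_k$. Add to $S$ a place with suitable Frobenius and take $x_v$ of valuation $-1$ there. The map then becomes zero.

Fix an odd integer $N>\sum\deg m_i$. For $v\in S$, let $R_v$ be a monic polynomial with $N$ distinct roots in $k_v$, all close to $x_v$. The id\`ele $\zeta_i$ of $k(m_i)$ equal to $R_v(x_i)$ above $S$ and to $1$ elsewhere is killed by all $\chi_i$. By class field theory, its class is a norm from $L_i$. Choose $v_0\notin S$ completely split in all the $L_i$.

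Divide the id\`ele class group of $k(m_i)$ by the closed subgroup generated by the local units outside $S$ and the completions above $v_0$. The quotient is compact. So the closed semigroup generated in it by the primes outside $S$ that split in $L_i$ is a subgroup. A character trivial on this subgroup becomes trivial on composition with the norm from $L_i$, because it is then trivial on a set of primes of density one. The subgroup therefore contains $\zeta_i^{-1}$. Thus there is $a_i\in k(m_i)$, arbitrarily close to $R_v(x_i)$ above $S$ and integral outside $S\cup\{v_0\}$, all of whose prime divisors outside $S$ split in $L_i$.

By interpolation and strong approximation away from $v_0$, there is a monic $R\in k[x]$ of degree $N$, integral outside $S\cup\{v_0\}$ and close to the $R_v$, with $R(x_i)=a_i$. Let $u$ be a closed point of odd degree of $R=0$. It has the required properties above $S$. Elsewhere it meets $m_i$ only at primes which divide $a_i$ or $v_0$, and these split in $L_i$.
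\end{proof}

\noindent\textbf{End of the proof of Theorem \ref{main}.}
Apply Proposition~\ref{fib} to small neighbourhoods of the real points of Lemma~\ref{local} and of the points of Lemma~\ref{aux}, the latter taken at distinct odd places. The cubic $g$ is irreducible over $k(u)$. So $u$ lifts to a single closed point of $V$, whose residue field $K$ has odd degree over $k$. Each local point of $V$ in Lemma~\ref{aux} is approximated at a place of $K$ with completion $k_v$. Hence $(\star)$ holds. If $k$ is totally real, then so are $k(u)$, $K$ and $K'=K(\sqrt D)$. Theorem~\ref{dp} gives $Y(K)\ne\varnothing$. Therefore $X(K)\neq\varnothing$, and so $X(k)\ne\varnothing$.\qed

\section*{Acknowledgements}

The descent in \S3 follows the method of Swinnerton-Dyer, in the form it takes for Kummer surfaces in \cite{SS,MS}, with local conditions changed one prime at a time as in \cite{MR}. The strategy of passing to a hyperplane section and an extension of odd degree is that of \cite{W1}. Detecting Heegner points by supersingular reduction is the idea behind the Jochnowitz congruences \cite{BD} and \cite{CV}. Lemma~\ref{move}(i) is close to an argument of Bella\"iche \cite{Be}. The debt of \S2 to \cite{OS,OA,BT} is described there.

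\end{document}
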